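# A reverse Miyaoka–Yau inequality and the Severi inequality for threefolds with large fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the optimal inequality $c_2\cdot H^{n-2}\le c_1^2\cdot H^{n-2}$ for every polarized smooth projective $n$-fold $(X,H)$ with large algebraic fundamental group, unless $X$ has a self-correspondence that fixes a divisor and acts trivially on that group. No linearity of the group is assumed. For $3$-folds of general type this gives $K_X^3\ge 24\chi(\omega_X)$. Both results come from a theorem on arbitrary minimal varieties of general type: if $c_2\cdot K^{n-2}\ge(1+\eta)K^n$, then either the Seshadri constant of $K$ is bounded along a divisor, or there is a self-correspondence of bounded degree.

## 1. Introduction

All varieties are complex and projective.

### 1.1. Motivation

Hu and Zhang [11] proved that $\mathrm{vol}(X)\ge\frac43\chi(\omega_X)$ for irregular $3$-folds of general type, and that those attaining equality are fibered by $(1,2)$-surfaces. For $n$-folds of maximal Albanese dimension one has the Severi inequality
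$$\mathrm{vol}(X)\ge 2\,n!\,\chi(\omega_X)$$
of Pardini [18], Barja [1] and Zhang [21], and double covers of abelian varieties attain it. In both cases the small volume is explained by a geometric structure, namely a family of small subvarieties or a cover of small degree. This leads to two questions.

* **(Q1)** What is the optimal inequality when neither structure is present?
* **(Q2)** Does it depend on the Albanese map, or does it hold for non-abelian fundamental groups too?

When the Albanese map is birational onto its image, Barja, Pardini and Stoppino [2] raised the constant $2\,n!$ to $\frac52\,n!$, which is $15$ for $3$-folds. For surfaces of this kind Reid [19] conjectured the optimal inequality $K^2\ge6\chi$, and Du and Ling [4] have recently proved it. These proofs use Pardini's covering trick. It produces base point free divisors of very small relative degree on abelian étale covers, and it is not available without the Albanese map.

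By Noether's formula, $K^2\ge 6\chi$ means $c_2\le c_1^2$. In dimension $n$ the corresponding inequality is
$$c_2\cdot K^{n-2}\le K^n. \tag{1.1}$$
Its direction is opposite to that of the Miyaoka–Yau inequality $c_2\cdot K^{n-2}\ge\frac{n}{2(n+1)}K^n$. For a smooth $3$-fold it reads $K^3\ge24\chi(\omega)$.

### 1.2. Main results

A *correspondence* on an $n$-fold $X$ is an irreducible $n$-dimensional subvariety $Z\subset X\times X$, other than the diagonal $\Delta$, that dominates both factors. It *fixes a divisor* if $Z\cap\Delta$ has dimension $n-1$. We write $\varepsilon(H;x)$ for the Seshadri constant of $H$ at $x$.

Our first result concerns (Q1). It involves neither the irregularity nor the fundamental group.

**Theorem 1.1.** *For $n\ge2$ and $\eta>0$ there are explicit constants $\sigma=\sigma(n,\eta)$ and $N=N(n,\eta)$ with the following property. Let $X$ be a minimal $n$-fold of general type with*
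$$c_2(X)\cdot K_X^{n-2}\ge(1+\eta)K_X^n .$$
*Then at least one of the following holds.*

1. *There is a prime divisor $R\subset X$ with $\varepsilon(K_X;x)\le\sigma$ for all $x\in R\cap X_{\rm reg}$.*
2. *There is a correspondence on $X$ that fixes a divisor and has degree at most $N$ over each factor.*

The threshold $1$ cannot be lowered, and neither alternative can be omitted (§5.2).

Our second result concerns (Q2). Following Kollár [13], $X$ has *large algebraic fundamental group* if the image of $\pi_1^{\rm alg}(W^\nu)\to\pi_1^{\rm alg}(X)$ is infinite for every irreducible subvariety $W$ of positive dimension, where $W^\nu$ is the normalization. Examples are varieties finite over an abelian variety or over a compact locally symmetric variety of non-compact type. The group need not be linear.

**Theorem 1.2.** *Let $X$ be a smooth variety of dimension $n\ge2$ with large algebraic fundamental group. Then at least one of the following holds.*

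1. *For every ample divisor $H$,*
$$c_2(X)\cdot H^{n-2}\le c_1(X)^2\cdot H^{n-2}.$$
2. *There are a normal variety $Z$ and two distinct finite surjective morphisms $p,q:Z\to X$ that agree on a divisor and satisfy $p^*Y\simeq q^*Y$ for every finite étale cover $Y\to X$.*

The model for (2) is a branched cover $X\to X_0$ that induces an isomorphism of fundamental groups, with $Z$ coming from a component of $X\times_{X_0}X$.

### 1.3. A corollary

In dimension three these theorems become statements of Severi type.

**Corollary 1.3.** *Let $X$ be a minimal $3$-fold of general type.*

1. *If $K_X^3\le(24-\eta)\chi(\omega_X)$ with $0<\eta<24$, then one of the alternatives of Theorem 1.1 holds, with constants depending only on $\eta$.*
2. *Suppose that $X$ is smooth with large algebraic fundamental group and has no pair $p,q$ as in Theorem 1.2 (2). Then*
$$K_X^3\ge24\chi(\omega_X),$$
*and the constant $24$ is optimal.*

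These results do not answer (Q1) completely. We do not treat divisors as in Theorem 1.1 (1), whereas [4] allows the Albanese map of a surface to contract curves. We do not prove that the correspondences found here come from a quotient of $X$. For $n\ge4$ we obtain (1.1), but not the expected inequality $\mathrm{vol}(X)\ge(n+1)!\,\chi(\omega_X)$.

### 1.4. Outline

As $k\to\infty$, the leading term of $\mathrm{ch}_2$ of the bundle of $k$-jets is a multiple of $c_1^2-c_2$. If Seshadri constants are large, this bundle is generated in codimension one by the sections of $ktH$ with $t$ small. We apply Bogomolov's inequality to the kernel of the evaluation map. In §2 we show that the curves responsible for strong instability of this kernel sweep out correspondences of bounded degree. In §3 we prove the inequality when there are no such correspondences, and deduce Theorem 1.1. Theorem 1.2 is proved in §4 and Corollary 1.3 in §5.

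Several ingredients have earlier sources. Du and Ling [4] study $c_1^2-c_2$ on the blow-up of the diagonal and use the divisor along which a correspondence meets the diagonal. Passing to étale covers to remove an error term is Pardini's idea [18]. Differentiating sections to force high multiplicity is due to Ein, Küchle, Lazarsfeld and Nakamaye [5, 6]. On abelian varieties, Seshadri constants were related to positivity along the diagonal in [15]. For Chern number bounds derived from the first jet bundle, see [12].

### 1.5. Notation and preliminaries

A variety is *minimal* if it has $\mathbb Q$-factorial terminal singularities and nef canonical divisor. Terminal varieties are smooth in codimension two.

Let $X$ be normal of dimension $n\ge2$ and smooth in codimension two. Let $H$ be an ample $\mathbb Q$-Cartier Weil divisor. A *general surface* $S$ or a *general curve* $C$ is an intersection of $n-2$ or $n-1$ general members of $|mH|$, for $m$ large and divisible. Both lie in $X_{\rm reg}$, and $c_2\cdot H^{n-2}$ is defined by restricting to $S$. For a torsion free sheaf $\mathcal E$ we put
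$$\deg\mathcal E=\frac{c_1(\mathcal E)\cdot H^{n-1}}{H^n},\qquad \mu(\mathcal E)=\frac{\deg \mathcal E}{\operatorname{rk}\mathcal E}.$$
For a smooth point $x$ and $\sigma>0$, we have $\varepsilon(H;x)>\sigma$ if and only if $H-\sigma E$ is ample on the blow-up of $x$. This condition is Zariski open in $x$.

We use the following known theorems.

* **(F1)** A semistable torsion free sheaf restricts to a semistable bundle on a general curve (Mehta–Ramanathan [16], Flenner [7]).
* **(F2)** If $X$ is not uniruled, then $\Omega_X|_C$ is nef on a general curve $C$ (Miyaoka [17]).
* **(F3)** A semistable torsion free sheaf $\mathcal G$ of rank $r$ on a smooth polarized surface satisfies $\mathrm{ch}_2(\mathcal G)\le c_1(\mathcal G)^2/2r$ (Bogomolov; see [10, Theorem 3.4.1]).
* **(F4)** If $X$ is smooth with large algebraic fundamental group, then for every $\sigma$ there is a finite étale cover on which the pullback of $H$ has Seshadri constant greater than $\sigma$ at every point (Di Cerbo–Di Cerbo [3]).

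## 2. Jet bundles and correspondences

### 2.1. Setting

In this section and in §3.1, $(X,H)$ is as in §1.5 and $X$ is not uniruled. Put $\kappa=K_X\cdot H^{n-1}/H^n$, which is non-negative by (F2). Fix an integer $b\ge1$ and a rational number $0<t\le\frac12$, and set
$$\delta=\frac tb,\qquad A=\frac{\kappa+(n+1)t}{\delta^n},\qquad d=\Big\lceil \frac At\Big\rceil,\qquad \sigma=\frac{(d+2)^n}{t}. \tag{2.1}$$
We assume that there is an open set $U\subset X_{\rm reg}$, with complement of codimension at least two in $X$, satisfying two conditions.

* **(S)** $\varepsilon(H;y)>\sigma$ for all $y\in U$.
* **(D)** For all $y\in U$ and $l\ge1$, there are first order differential operators $\mathcal O(lH)\to\mathcal O((l+b)H)$ on $X_{\rm reg}$ whose symbols span $T_yX$.

Since $X$ is normal, these operators act on global sections. If $F\in H^0(X,lH)$ vanishes to order exactly $j$ at $y\in U$, then (D) gives a composition $\Theta$ of $j$ such operators with $(\Theta F)(y)\ne0$.

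A *multisection* is an irreducible $n$-dimensional subvariety $Z\ne\Delta$ of $X\times X$ that dominates the first factor. Choose a smooth model $\widetilde Z$, with projections $p,q$ to $X$, on which the scheme $(p,q)^{-1}(\Delta)$ is a Cartier divisor $D_Z$. Put
$$a_i(Z)=\frac{(p^*H)^{n-i}\cdot(q^*H)^i}{H^n},\qquad e(Z)=\frac{D_Z\cdot(p^*H)^{n-1}}{H^n}.$$
These numbers do not depend on the model. We have $a_0=\deg p$ and $a_n=\deg q$, and $e(Z)>0$ if and only if $\dim (Z\cap\Delta)=n-1$.

**Definition 2.1.** A multisection $Z$ is *negative* if $e(Z)>8t\,(a_0(Z)+a_1(Z))$.

### 2.2. Jet bundles

Let $s>0$ be rational, and let $k$ be such that $ksH$ is Cartier. Put $V_{s,k}=H^0(X,ksH)$. Let $\mathcal J_{s,k}$ be the bundle of jets of order less than $k$ of $\mathcal O(ksH)$ on $X_{\rm reg}$. Its fiber at $x$ is $\mathcal O(ksH)/\mathfrak m_x^k$.

**Lemma 2.2.** *As $k\to\infty$,*
$$c_1(\mathcal J_{s,k})=\frac{k^{n+1}}{(n+1)!}\big(K_X+(n+1)sH\big)+O(k^n),$$
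$$\mathrm{ch}_2(\mathcal J_{s,k})=\frac{k^{n+2}}{(n+2)!}\Big(c_1^2-c_2+(n+2)s\,K_XH+\tbinom{n+2}2s^2H^2\Big)+O(k^{n+1}).$$

*Proof.* The bundle has a filtration with quotients $\mathrm{Sym}^j\Omega_X\otimes\mathcal O(ksH)$ for $0\le j<k$. Let $x_1,\dots,x_n$ be the Chern roots of $\Omega_X$. Then the Chern roots of $\mathcal J_{s,k}$ are $\sum w_ix_i+ksH$, where $w\in\mathbb N^n$ and $|w|<k$.

The leading terms are therefore integrals over the standard simplex. The integrals of $1$, $w_i$, $w_i^2$ and $w_iw_j$ (for $i\ne j$) are $\frac1{n!}$, $\frac1{(n+1)!}$, $\frac2{(n+2)!}$ and $\frac1{(n+2)!}$. It remains to note that $\sum_{i\le j}x_ix_j=c_1^2-c_2$. ∎

**Lemma 2.3.** *Let $s\ge t$, and let $k$ be large and divisible. For any $r\le d+2$ distinct points $y_1,\dots,y_r\in U$, the map $V_{s,k}\to\bigoplus_i\mathcal O(ksH)/\mathfrak m_{y_i}^k$ is surjective.*

*Proof.* By (S), $\frac srH-E_i$ is ample on the blow-up of $y_i$. Hence $sH-\sum E_i$ is ample on the blow-up of all $r$ points. These blow-ups form a flat projective family over the configuration space of $r$ points of $U$. Relative Serre vanishing and base change give the assertion, with $k$ independent of the points. ∎

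For the rest of §2, fix $k$ such that $\delta k$ is an integer, Lemma 2.3 holds for $s=t$, and
$$\deg\mathcal J_{t,k}\le A\,k\binom{\delta k+n-1}{n}. \tag{2.2}$$
This is possible because, by Lemma 2.2, the ratio of the two sides of (2.2) tends to $\frac1{n+1}$.

Let $\mathcal M$ be the kernel of the surjection $V_{t,k}\otimes\mathcal O_U\to\mathcal J_{t,k}|_U$, extended to a reflexive sheaf on $X$. Its fiber at $x\in U$ is the space of sections vanishing to order at least $k$ at $x$. Since $\mathcal M$ is a subsheaf of a trivial bundle, all its Harder–Narasimhan slopes are non-positive.

For $\tau>0$, let $\mathcal M^\tau$ be the largest step of the Harder–Narasimhan filtration whose slopes are all at least $-\tau k$. Let $U'\subset U$ be the open set on which all steps are subbundles. Its complement has codimension at least two. For $x\in U'$ put
$$B_\tau(x)=\{\,y\in U\setminus\{x\}\ :\ \operatorname{ord}_yF\ge\delta k\ \text{ for all }F\in\mathcal M^\tau|_x\,\}.$$
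These sets decrease as $\tau$ increases.

**Lemma 2.4.** *If $\tau\ge t$ and $x\in U'$, then $B_\tau(x)$ has at most $A/\tau$ points.*

*Proof.* The slopes of $\mathcal M/\mathcal M^\tau$ are less than $-\tau k$, and the other slopes of $\mathcal M$ are non-positive. Hence
$$\tau k\cdot\operatorname{rk}(\mathcal M/\mathcal M^\tau)\le-\deg\mathcal M=\deg\mathcal J_{t,k}.$$
Take distinct points $y_1,\dots,y_r\in B_\tau(x)$ with $r\le d+1$. By Lemma 2.3, applied to $x,y_1,\dots,y_r$, the fiber $\mathcal M|_x$ maps onto $\bigoplus_i\mathcal O(ktH)/\mathfrak m_{y_i}^{\delta k}$. This map kills $\mathcal M^\tau|_x$, so
$$r\binom{\delta k+n-1}n\le\operatorname{rk}(\mathcal M/\mathcal M^\tau).$$
By (2.2) we get $r\le A/\tau\le d$. In particular $r=d+1$ is impossible, so the bound applies to all of $B_\tau(x)$. ∎

### 2.3. Curves with large contact

Let $C\subset U'$ be a general curve. By (F1), the Harder–Narasimhan filtration of $\mathcal M$ restricts to that of $\mathcal M|_C$.

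A *test curve* over $C$ is a smooth irreducible projective curve $\Gamma$ with morphisms $u:\Gamma\to C$ and $v:\Gamma\to X$, where $u$ is non-constant and $u\ne v$. Its *contact divisor* is $D=(u,v)^{-1}(\Delta)$. We put
$$\alpha=\deg u^*H,\qquad\beta=\deg v^*H,\qquad e=\deg D,$$
using the usual degree on $\Gamma$.

The next lemma is the main step of the proof.

**Lemma 2.5.** *Suppose that $e>8t(\alpha+\beta)$, and put $\tau=e/4\alpha$. Then $\tau>t$, and $v(z)\in B_\tau(u(z))$ for general $z\in\Gamma$.*

*Proof.* The first assertion is clear. Since $e>0$, the image of $v$ meets $C\subset U$. So $v(z)\in U\setminus\{u(z)\}$ for general $z$. Suppose that for such a $z$ some element of $\mathcal M^\tau|_{u(z)}$ vanishes to order $j<\delta k$ at $v(z)$.

Put $l=kt+jb$. By (D), there is a differential operator $\Theta:H^0(X,ktH)\to H^0(X,lH)$ of order $j$ whose value on that element does not vanish at $v(z)$. Assume first that $lH$ is Cartier. Applying $\Theta$ and evaluating along $v$ gives a non-zero homomorphism
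$$\varphi:u^*\mathcal M^\tau\subset V_{t,k}\otimes\mathcal O_\Gamma\xrightarrow{\ \Theta\ }H^0(X,lH)\otimes\mathcal O_\Gamma\longrightarrow v^*\mathcal O(lH).$$

Let $\mathcal I$ be the ideal of the graph of $u$ in $\Gamma\times X$. A local section of $u^*\mathcal M$, viewed on $\Gamma\times X$, lies in $\mathcal I^k$. Its image under $\Theta$ therefore lies in $\mathcal I^{k-j}$. On the graph of $v$, the ideal $\mathcal I$ generates $\mathcal O_\Gamma(-D)$. Hence $\varphi$ takes values in $v^*\mathcal O(lH)\otimes\mathcal O_\Gamma(-(k-j)D)$. The minimal slope of $u^*\mathcal M^\tau$ is at least $-\tau k\alpha$, so
$$-\tau k\alpha\le l\beta-(k-j)e. \tag{2.3}$$

If $lH$ is not Cartier, choose $r$ with $rlH$ Cartier and multiply $r$ sections before evaluating. This gives a non-zero homomorphism
$$\mathrm{Sym}^r(u^*\mathcal M^\tau)\to v^*\mathcal O(rlH)\otimes\mathcal O_\Gamma(-r(k-j)D).$$
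In characteristic zero, $\mathrm{Sym}^r$ multiplies the minimal slope by $r$. So (2.3) holds in this case too.

Now $l\le2kt$, $k-j\ge k/2$ and $\tau\alpha=e/4$. Thus (2.3) gives $e\le8t\beta$, a contradiction. ∎

### 2.4. Negative multisections

**Proposition 2.6.** *In the setting of §2.1, the following hold.*

1. *There are finitely many negative multisections, and the sum of their degrees $a_0(Z)$ is at most $d$.*
2. *Every negative multisection is a correspondence that fixes a divisor, and $a_n(Z)\le d^n$.*
3. *If there is no negative multisection, then $e\le8t(\alpha+\beta)$ for every test curve over a general curve $C$.*

*Proof.* Let $Z$ be a multisection, and let $C$ be general with respect to it. By Bertini's theorem, $\Gamma_Z=p^{-1}(C)\subset\widetilde Z$ is smooth and irreducible, and it is birational onto its image in $X\times X$. It is a test curve with
$$(\alpha,\beta,e)=(H\cdot C)\,\big(a_0(Z),a_1(Z),e(Z)\big). \tag{2.4}$$

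(1) Take any finite set of negative multisections, and take $C$ general with respect to all of them. Their fibers over a general $x\in C$ are disjoint, and the fiber of $Z$ has $a_0(Z)$ points. By Lemma 2.5 these points all lie in $B_t(x)$. By Lemma 2.4 there are at most $d$ of them.

(2) Let $Z$ be negative. It meets $\Delta$ in a divisor because $e(Z)>0$. Lemmas 2.4 and 2.5, with $\tau=e(Z)/4a_0$, give $a_0\le A/\tau$, that is, $e(Z)\le4A$. Therefore
$$a_0+a_1<\frac{e(Z)}{8t}\le d.$$
The Khovanskii–Teissier inequalities [14, §1.6] give
$$a_i\le a_1^i/a_0^{i-1}\le d^{\,i}\qquad(1\le i\le n).$$

It remains to prove that $q$ is dominant. Suppose that it is not. Since $p=q$ on $D_Z$ and $e(Z)>0$, the image of $q$ is a prime divisor $R$. Let $\Phi$ be the fiber of $q:\widetilde Z\to R$ over a general point $y\in R\cap U$. Then $(q^*H)^{n-1}\equiv(H^{n-1}\cdot R)\,\Phi$.

No component of $\Phi$ lies in $D_Z$, and $D_Z|_\Phi$ is defined by the inverse image of $\mathfrak m_y$ under $p$. By (S),
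$$D_Z\cdot\Phi=\operatorname{mult}_y(p_*\Phi)\le\frac{p^*H\cdot\Phi}{\sigma}.$$
Since $D_Z\cdot(p^*H)^{n-1}=D_Z\cdot(q^*H)^{n-1}$, it follows that
$$e(Z)\le\frac{a_{n-1}}\sigma\le\frac{d^{\,n-1}}\sigma<t.$$
This contradicts the negativity of $Z$.

(3) The set $B=\{(x,y):x\in U',\ y\in B_t(x)\}$ is locally closed in $X\times X$. By Lemma 2.4 it is quasi-finite over $U'$. So the closure of each of its finitely many components either is a multisection or does not dominate the first factor. Choose $C$ general with respect to all these components.

Suppose that a test curve $\Gamma$ satisfies $e>8t(\alpha+\beta)$. By Lemma 2.5 it maps into the closure $Z$ of a component of $B$. The first projection of $Z$ contains $C$, so $Z$ is a multisection and $\Gamma$ is a finite cover of $\Gamma_Z$. By (2.4), $Z$ is negative. ∎

## 3. The reverse Miyaoka–Yau inequality

### 3.1. The case without negative multisections

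We keep the setting of §2.1, and assume in this subsection that there is no negative multisection. Let $C\subset S$ be a general curve in a general surface. We choose $C\subset U'$ so that both (F2) and Proposition 2.6 (3) apply to it.

Let $W$ be the blow-up of $C\times X$ along the graph of the inclusion $C\subset X$, and let $E$ be the exceptional divisor. Denote by $H_1$ and $H_2$ the pullbacks of $H$ from the two factors.

**Lemma 3.1.** *The divisor $9t(H_1+H_2)-E$ is ample on $W$.*

*Proof.* We first show that $P=8t(H_1+H_2)-E$ is nef. There are three kinds of irreducible curves on $W$.

* A curve in a fiber of $W\to C$ has positive $P$-degree by (S).
* A curve in $E$ has non-negative $P$-degree. Indeed, $E=\mathbb P(\Omega_X|_C)$, and $-E|_E$ is the tautological class, which is nef by (F2).
* The normalization of any other curve is a test curve. Its $P$-degree is $8t(\alpha+\beta)-e$, which is non-negative by Proposition 2.6 (3).

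The divisor $P$ is also relatively ample over $C\times X$. So $\rho P+t(H_1+H_2)$ is ample for small $\rho>0$. Adding the nef divisor $(1-\rho)P$ proves the lemma. ∎

**Proposition 3.2.** *Suppose that there is no negative multisection, and put $s=9t$. Then*
$$\frac{(c_2-c_1^2)\cdot H^{n-2}}{H^n}\le(n+2)\,s\,\Big(\frac32\kappa+(n+1)s\Big).$$

*Proof.* Keep $C$ and $S$ fixed, and let $l$ be large and divisible. Put $\mathcal J=\mathcal J_{s,l}|_S$, and let $\mathcal K$ be the kernel of $V_{s,l}\otimes\mathcal O_S\to\mathcal J$. By Lemma 2.3, the cokernel is supported on the finite set $S\setminus U$. Hence
$$c_1(\mathcal K)=-c_1(\mathcal J),\qquad-\mathrm{ch}_2(\mathcal J)\le\mathrm{ch}_2(\mathcal K). \tag{3.1}$$

Put $h=H^2\cdot S$. Let $\mathcal G_i$ be the Harder–Narasimhan factors of $\mathcal K$ with respect to $H|_S$. Write $r_i$ for their ranks and $\mu_i=c_1(\mathcal G_i)\cdot H/r_ih$ for their slopes. All $\mu_i$ are non-positive, and Lemma 2.2 gives
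$$\sum_i r_i|\mu_i|=\frac{l^{n+1}}{(n+1)!}\big(\kappa+(n+1)s\big)+O(l^n). \tag{3.2}$$

Next we bound each slope. The direct image of $\mathcal O_W(ls(H_1+H_2)-lE)$ on $C$ is $\mathcal K(lsH)|_C$. Lemma 3.1, Serre vanishing and the Leray spectral sequence give
$$H^1\big(C,\mathcal K(lsH)|_C\big)=0.$$
The factor $\mathcal G$ of smallest slope is a quotient of $\mathcal K$, so $\chi(\mathcal G(lsH)|_C)\ge0$. By Riemann–Roch on the fixed curve $C$,
$$|\mu_i|\le ls+O(1)\quad\text{for all }i. \tag{3.3}$$

By (F3) and the Hodge index theorem, $\mathrm{ch}_2(\mathcal G_i)\le\frac h2r_i\mu_i^2$. Together with (3.1), (3.2) and (3.3), this gives
$$-\frac{\mathrm{ch}_2(\mathcal J)}h\le\frac12\sum_ir_i\mu_i^2\le\frac{l^{n+2}}{(n+1)!}\cdot\frac s2\big(\kappa+(n+1)s\big)+O(l^{n+1}).$$
Compare the coefficients of $l^{n+2}$ using Lemma 2.2. We obtain
$$\frac{(c_2-c_1^2)\cdot H^{n-2}}{H^n}-(n+2)s\kappa-\binom{n+2}2s^2\le\frac{n+2}2\,s\,\big(\kappa+(n+1)s\big),$$
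which is the required inequality. ∎

### 3.2. Differential operators

We now verify condition (D) in the two cases we need. Let $f_i$ be a section of $\mathcal O(l_iH)$ for $0\le i\le n$. In a local trivialization of $\mathcal O(H)$, set
$$\mathrm{Jac}(f_0,\dots,f_n)=\sum_{i=0}^n(-1)^i\,l_if_i\;df_0\wedge\dots\wedge\widehat{df_i}\wedge\dots\wedge df_n .$$
Replacing each $f_i$ by $g^{l_i}f_i$, for a unit $g$, multiplies this expression by $g^{\sum l_i}$. So it defines a section of $K_X+(\sum l_i)H$ on $X_{\rm reg}$.

Suppose that $s_0,\dots,s_n\in H^0(X,mH)$ satisfy $s_0(y)\ne0$, and that $z_i=s_i/s_0$ are local coordinates at $y$. For $1\le i\le n$, define
$$\theta_i(F)=\mathrm{Jac}(F,s_0,\dots,\widehat{s_i},\dots,s_n). \tag{3.4}$$
This is a first order operator $\mathcal O(lH)\to\mathcal O(K_X+(l+nm)H)$. In an analytic trivialization with $s_0=1$ it equals $\pm m\,\frac{\partial F}{\partial z_i}\,dz_1\wedge\dots\wedge dz_n$. So the symbols of the $\theta_i$ span $T_yX$.

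**Lemma 3.3.**

1. *Let $X$ be terminal with $H=K_X$ ample. Then (D) holds with $b=2n+1$ at every smooth point $y$ with $\varepsilon(K_X;y)>n+1$.*
2. *Let $X$ be smooth and $H$ ample. Then there is an integer $b$ for which (D) holds at every point of every finite étale cover of $X$, polarized by the pullback of $H$.*

*Proof.* (1) Let $\pi:X'\to X$ be the blow-up of $y$, with exceptional divisor $E_y$. Then
$$2\pi^*K_X-2E_y=K_{X'}+\big(\pi^*K_X-(n+1)E_y\big),$$
and the divisor in brackets is ample. By Kawamata–Viehweg vanishing [9, Theorem 1-2-5], $H^0(X,2K_X)$ generates $1$-jets at $y$. Apply (3.4) with $m=2$.

(2) Choose $m$ with $mH$ very ample and $m'\ge1$ with $m'H-K_X$ globally generated. Multiply the operators (3.4) by sections of $m'H-K_X$. This gives (D) on $X$ with $b=nm+m'$. Differential operators and their symbols pull back under étale maps. ∎

### 3.3. Proof of Theorem 1.1

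Put $\kappa=1$ and $b=2n+1$. Choose a rational $0<t\le\frac12$ such that $s=9t$ satisfies
$$(n+2)\,s\,\Big(\frac32+(n+1)s\Big)<\eta.$$
Define $d$ and $\sigma$ by (2.1), and put $N=d^n$. These numbers depend only on $n$ and $\eta$, and $\sigma>n+1$.

Suppose that alternative (1) fails. Let $X\to X_0$ be the morphism to the canonical model. The Seshadri constant of $K_X$ is zero at every smooth point of $X$ lying on a contracted curve, so no divisor is contracted. Hence $X_0$ is terminal, and the morphism is an isomorphism over the smooth locus of $X_0$. A general surface of $X_0$ lies in that locus. So $K^n$ and $c_2\cdot K^{n-2}$ are the same on $X$ and on $X_0$.

Let $U\subset (X_0)_{\rm reg}$ be the open set on which $\varepsilon(K_{X_0};\cdot)>\sigma$. Since (1) fails, its complement contains no divisor. Thus $(X_0,K_{X_0})$ satisfies (S), and it satisfies (D) by Lemma 3.3 (1).

By the choice of $t$, the conclusion of Proposition 3.2 is false for $X_0$. So $X_0$ has a negative multisection. By Proposition 2.6, it is a correspondence that fixes a divisor and has degrees at most $d$ and $d^n$. Its strict transform in $X\times X$ gives alternative (2). ∎

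## 4. Varieties with large fundamental group

In this section we prove Theorem 1.2. Let $X$ be smooth with large algebraic fundamental group. It contains no rational curve, so neither $X$ nor any étale cover of it is uniruled. Suppose that
$$(c_2-c_1^2)\cdot H^{n-2}=\eta H^n,\qquad\eta>0,$$
for some ample divisor $H$. We must construct the pair $p,q$.

The numbers $\eta$ and $\kappa$ do not change under étale covers. Take $b$ as in Lemma 3.3 (2). Fix $t$ so small that the right-hand side in Proposition 3.2 is less than $\eta$, and define $d$ and $\sigma$ by (2.1).

Choose a tower $\dots\to X_2\to X_1\to X$ of connected Galois étale covers, with groups $G_i$, that is cofinal among all connected finite étale covers. Seshadri constants do not decrease under étale pullback. So by (F4) we may assume that every $X_i$ satisfies (S) with $U=X_i$.

Let $\mathcal N_i$ be the set of negative multisections of $X_i$. It is non-empty by Proposition 3.2 and finite by Proposition 2.6. It is stable under the diagonal action of $G_i$.

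**Lemma 4.1.** *For $j\ge i$, the image in $X_i\times X_i$ of a member of $\mathcal N_j$ belongs to $\mathcal N_i$.*

*Proof.* Let $Z\in\mathcal N_j$ have image $Z'$. The preimage of the diagonal of $X_i$ is a disjoint union of graphs of deck transformations. Since $Z$ meets the diagonal of $X_j$ and differs from it, $Z$ is not one of these graphs. So $Z'$ is a multisection.

Choose smooth models with a morphism $g:\widetilde Z\to\widetilde Z'$. The two pullbacks of $H$ on $\widetilde Z$ come from $\widetilde Z'$, and $D_Z\le g^*D_{Z'}$. By the projection formula, $Z'$ is negative. ∎

*Proof of Theorem 1.2.* An inverse limit of non-empty finite sets is non-empty. So there are $Z_i\in\mathcal N_i$ such that $Z_{i+1}$ maps onto $Z_i$ for all $i$.

Put $T_i=(X_i\times X_i)/G_i$, where $G_i$ acts diagonally. This is the étale cover of $X\times X$ that parametrizes isomorphisms between the $G_i$-torsors $\mathrm{pr}_1^*X_i$ and $\mathrm{pr}_2^*X_i$. Let $Z_i'\subset T_i$ be the image of $Z_i$.

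With respect to the first projection, $X_i\times X_i=X_i\times_XT_i$. Under this identification, the preimage of $Z_i'$ is the union of the $G_i$-translates of $Z_i$. All these translates are negative. By Proposition 2.6 (1), the first projection $Z_i'\to X$ has degree at most $d$.

It follows that the finite surjective morphisms $Z_{i+1}'\to Z_i'$ are birational for all large $i$. Let $Z$ be the common normalization of these varieties, and let $p,q:Z\to X$ be the two projections. By Proposition 2.6 (2), they are surjective and agree on a divisor. They are distinct because, as in the proof of Lemma 4.1, $Z_i$ is not the graph of a deck transformation.

The morphism $(p,q):Z\to X\times X$ lifts to every $T_i$. Hence $p^*X_i\simeq q^*X_i$ as $G_i$-torsors for all $i$. By cofinality, $p^*Y\simeq q^*Y$ for every finite étale cover $Y\to X$.

Finally, suppose that $p$ contracts a curve $\Gamma\subset Z$. Since $(p,q)$ is finite, $q(\Gamma)$ is a curve. On the other hand, $q^*Y\simeq p^*Y$ is trivial on $\Gamma$ for every $Y$. This is impossible because the algebraic fundamental group of $X$ is large. So $p$ is finite, and the same argument applies to $q$. ∎

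**Remark 4.2.** Alternative (2) of Theorem 1.2 cannot occur if the Albanese map $a$ of $X$ is birational onto its image. Indeed, for every finite étale cover $Y$, the covers $p^*Y$ and $q^*Y$ constructed above are isomorphic compatibly with the Galois action. So $p$ and $q$ induce the same map on first homology, and $a\circ p-a\circ q$ is constant. This constant is zero because $p$ and $q$ agree somewhere. Hence $p=q$, a contradiction. Thus the construction in the proof cannot be carried out for such an $X$, and alternative (1) holds.

## 5. Threefolds and examples

### 5.1. Proof of Corollary 1.3

For a terminal $3$-fold, Reid's formula [20, Corollary 10.3] gives
$$24\chi(\omega_X)=K_X\cdot c_2(X)-\sum_P\Big(r_P-\frac1{r_P}\Big)\le K_X\cdot c_2(X),$$
where the sum runs over the basket of $X$.

If $K_X^3\le(24-\eta)\chi(\omega_X)$, then $K_X\cdot c_2(X)\ge\frac{24}{24-\eta}K_X^3$. So (1) follows from Theorem 1.1.

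In (2), Theorem 1.2 gives $c_2\cdot H\le K_X^2\cdot H$ for every ample $H$, and hence for the nef divisor $K_X$. Thus $24\chi(\omega_X)\le K_X^3$. The first example below shows that the constant is optimal. ∎

### 5.2. Optimality

**The constants $1$ and $24$.** Let $X$ be a smooth ample divisor in an abelian variety of dimension $n+1$. The conormal sequence gives $c(\Omega_X)=(1-K_X)^{-1}$, so $c_2=c_1^2$. For $n=3$ this says that $K_X^3=24\chi(\omega_X)$.

Such an $X$ has large algebraic fundamental group, and its Albanese map is an embedding. It has no pair $p,q$ as in Theorem 1.2 (2) when the ambient abelian variety is very general and $X$ is a general very ample divisor. To see this, note that $p_*$ and $q_*$ have the same kernel on first homology, because they pull back the same abelian covers. Since the abelian variety has endomorphism ring $\mathbb Z$, we get $\lambda p-\lambda'q=\text{constant}$ for some non-zero integers $\lambda,\lambda'$. The maps agree on a divisor, which $p$ does not contract. This forces $\lambda=\lambda'$, and then $p=q$.

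For Theorem 1.1, take $X$ very general of high degree, again with very general ambient abelian variety. The Seshadri constants of $K_X=X|_X$ then tend to infinity at all points. The same holds for very general hypersurfaces of high degree in $\mathbb P^{n+1}$, for which $c_2\cdot K^{n-2}/K^n$ tends to $1$. These hypersurfaces have no correspondence of bounded degree [8]. So $1+\eta$ cannot be replaced by any number less than $1$.

**Correspondences cannot be omitted.** Let $X$ be a cyclic cover of degree $r\ge2$ of an abelian $n$-fold, branched along a smooth ample divisor. Let $R$ be the reduced ramification divisor. Then $c(\Omega_X)=(1-R)/(1-rR)$, so
$$c_2=\frac r{r-1}\,c_1^2 .$$
For $n=3$ this gives $K_X^3=24(1-\frac1r)\chi(\omega_X)$, with ratios $12,16,18,\dots$ tending to $24$. These varieties have large algebraic fundamental group, and their Seshadri constants become arbitrarily large on étale covers. So alternative (2) is needed in both main theorems.

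**Small Seshadri constants cannot be omitted.** Let $X$ be a very general hypersurface of a fixed degree $m\ge 2n+2$ in $\mathbb P^{n+1}$. It satisfies $c_2\cdot K_X^{n-2}>K_X^n$, with relative excess of order $1/m$, and the Seshadri constants of $K_X$ are bounded in terms of $m$. More relevantly, the $3$-folds on the Noether–Severi line of [11] have unbounded volume and satisfy $K_X\cdot c_2=18K_X^3$. They are fibered by $(1,2)$-surfaces, so $\varepsilon(K_X;x)\le1$ at every smooth point. Thus condition (S) does not follow from large volume, and the bounded Seshadri constants in Theorem 1.1 (1) do occur.
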